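\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\ubc{\operatorname{ubc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{On unconditional sections of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to logarithmic factors, how close to an unconditional body a
$k$-dimensional section of an arbitrary centrally symmetric convex body can be chosen.
Namely, for $2\leq k\leq n$, every $n$-dimensional normed space has a $k$-dimensional
subspace whose unconditional basis constant is at most
$$
  C\Big(\log^2 k+\frac{k}{\sqrt n}\,\log^3 k\Big).
$$
Thus the lower bound $ck/\sqrt n$ of Figiel and Johnson is sharp up to logarithms.
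For $k\leq n^{1/2-\delta}$ the bound improves to $C(\delta)\log k$.
A logarithmic loss is unavoidable: we construct an $n$-dimensional space in which every
subspace of dimension at least $n^{0.49}$ has unconditional basis constant at least
$c\log n/\log\log n$.
\end{abstract}

\maketitle

\section{Introduction.}

The search for large subspaces with a regular structure inside an arbitrary
finite-dimensional normed space goes back to Dvoretzky's theorem. Here the structure
we ask for is an unconditional basis, a case studied in \cite{AmM, FJ, AlM, KN}.
Recall that the \emph{unconditional constant} of linearly independent vectors
$v_1,\dots,v_k$ in a normed space is the least $u$ such that
$$
  \Big\|\sum_{j=1}^k \eps_j a_j v_j\Big\|\leq u\,\Big\|\sum_{j=1}^k a_j v_j\Big\|
  \qquad\text{for all } a_j\in\R,\ \eps_j=\pm1 .
$$
The infimum of these constants over all bases of a space $E$ is denoted by $\ubc(E)$.
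It equals the Banach--Mazur distance from the unit ball of $E$ to the class of
\emph{unconditional bodies}, that is, convex bodies symmetric in all coordinate
hyperplanes. The problem is to find the order of
$$
  u(n,k):=\sup_{\dim X=n}\ \ \inf_{E\subset X,\ \dim E=k}\ \ubc(E).
$$
This quantity is non-decreasing in $k$.

Figiel, Kwapie\'n and Pe{\l}czy\'nski \cite{FKP} proved that $u(n,n)$ has order
$\sqrt n$. Figiel and Johnson \cite{FJ} then found spaces all of whose large subspaces
are far from unconditional. Their result gives
\begin{equation}\label{FJbound}
  u(n,k)\geq c\,\frac{k}{\sqrt n}.
\end{equation}
In particular, a bounded constant cannot be guaranteed beyond dimension $C\sqrt n$.

The general upper bounds known to us come from Euclidean and cubical subspaces.
The isomorphic Dvoretzky theorem of Milman and Schechtman \cite{MS} (see also
\cite{Gu}) yields
$$
  u(n,k)\leq C\max\Big\{1,\sqrt{\frac{k}{\log(1+n/k)}}\Big\}.
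$$
Alon and Milman \cite{AlM} (see also Talagrand \cite{Ta}) showed that every
$n$-dimensional space contains an almost isometric copy of $\ell_2^k$ or of
$\ell_\infty^k$ with $k\geq\exp(c\sqrt{\log n})$, so $u(n,k)$ is bounded up to this
dimension. Klartag and Novikov \cite{KN} studied the dependence on $\eps$ for
$(1+\eps)$-unconditional subspaces of logarithmic dimension. Amir and Milman
\cite{AmM} and Gowers \cite{Go} obtained polynomial dimensions under additional
assumptions, such as polynomial growth of Rademacher averages. Euclidean and cubical
subspaces cannot match \eqref{FJbound} near $k=\sqrt n$: in $\ell_8^n$, subspaces of
this dimension are polynomially far from both $\ell_2^k$ and $\ell_\infty^k$.

These results leave two questions. Does \eqref{FJbound} give the right order of
$u(n,k)$? Can dimension $c\sqrt n$ be reached with a bounded constant?
Our main result answers the first one affirmatively, up to logarithmic factors.

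\begin{theorem}\label{main}
Let $2\leq k\leq n$. Every $n$-dimensional normed space has a $k$-dimensional
subspace $E$ such that
$$
  \ubc(E)\leq C\Big(\log^2 k+\frac{k}{\sqrt n}\,\log^3 k\Big),
$$
where $C$ is an absolute constant. If $0<\delta<1/2$ and $k\leq n^{1/2-\delta}$, then
$E$ can be chosen so that $\ubc(E)\leq C(\delta)\log k$.
\end{theorem}

The answer to the second question is negative, by a power of $n$.

\begin{theorem}\label{lower}
For every sufficiently large $n$ there is an $n$-dimensional normed space $X$ such
that every subspace $E\subset X$ with $\dim E\geq n^{0.49}$ satisfies
$$
  \ubc(E)\geq c\,\frac{\log n}{\log\log n},
$$
where $c>0$ is an absolute constant.
\end{theorem}

Together with \eqref{FJbound}, the two theorems show that, for fixed $\beta$ and
$n\to\infty$,
$$
  u\big(n,\lceil n^\beta\rceil\big)=
  \begin{cases}
    (\log n)^{1+o(1)} & \text{if } 0.49\leq\beta<1/2,\\[2pt]
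    n^{\beta-1/2}\,(\log n)^{O(1)} & \text{if } 1/2\leq\beta\leq1.
  \end{cases}
$$

The subspace in Theorem~\ref{main} is spanned by a random subset of a
Dvoretzky--Rogers sequence. To compare a vector with its restriction to $s$
coordinates, we test it against a functional fixed before the subset is drawn.
Outside these $s$ coordinates the functional turns out to be significant on at most
$(1-\gamma)s$ of the selected ones, and this allows an induction on $s$.
The space in Theorem~\ref{lower} combines a Kashin subspace of $\ell_\infty^{2n}$, in
the spirit of \cite{FJ}, with a finite random version of the coding of Maurey and
Rosenthal \cite{MR}.

By duality, Theorem~\ref{main} applies to projections as well as to sections.

\begin{corollary}\label{dual}
Let $2\leq k\leq n$. Every centrally symmetric convex body $K\subset\R^n$ has a
$k$-dimensional central section and a $k$-dimensional orthogonal projection, each
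within Banach--Mazur distance
$$
  C\Big(\log^2 k+\frac{k}{\sqrt n}\,\log^3 k\Big)
$$
of an unconditional body.
\end{corollary}

\section{Preliminaries.}

All spaces are real. The letters $c$ and $C$ denote positive absolute constants whose
values may vary. We put $[m]=\{1,\dots,m\}$ and write $|A|$ for the cardinality of a
finite set $A$. The $\ell_p$-norm is denoted by $\|\cdot\|_p$ and its unit ball in
$\R^m$ by $B_p^m$. Coordinates of a vector $a$ are written $a_i$ or $a(i)$. For
$J\subset[m]$, the vector $a\one_J$ agrees with $a$ on $J$ and vanishes elsewhere.

We use three classical results. The first is the proportional Dvoretzky--Rogers
factorization of Bourgain and Szarek \cite{BS}.

\begin{fact}\label{DR}
There is an absolute constant $\alpha_0>0$ such that every $n$-dimensional normed
space contains vectors $x_1,\dots,x_m$, with $m\geq n/2$, satisfying
$$
  \alpha_0\|a\|_\infty\leq\Big\|\sum_{i=1}^m a_ix_i\Big\|\leq\|a\|_2
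  \qquad\text{for all } a\in\R^m .
$$
\end{fact}

The next two are due to Kashin \cite{Ka} and Vaaler \cite{Va}, respectively.

\begin{fact}\label{Kashin}
There is an absolute constant $\kappa>0$ such that for every $n$ some
$n$-dimensional subspace $X_n\subset\R^{2n}$ satisfies
$\|x\|_1\geq\kappa\sqrt n\,\|x\|_2$ for all $x\in X_n$.
\end{fact}

\begin{fact}\label{Vaaler}
Every $k$-dimensional central section of $B_\infty^N$ has $k$-dimensional volume at
least $2^k$.
\end{fact}

We also need Chernoff's inequalities. They hold for sampling without replacement by
\cite[Theorem~4]{Ho}.

\begin{fact}\label{Chernoff}
Let $Y$ be a sum of independent $[0,1]$-valued random variables, or the sum of a
uniform sample without replacement from a finite list of numbers in $[0,1]$.
If $\E Y\leq\mu$, then
$$
  \P\{Y\geq2\mu\}\leq e^{-\mu/3}
  \qquad\text{and}\qquad
  \P\{Y\geq h\}\leq2^{-h}\quad\text{for } h\geq6\mu .
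$$
If $\E Y=\mu$, then $\P\{Y\leq\mu/2\}\leq e^{-\mu/8}$.
\end{fact}

\section{Auxiliary results.}

The first lemma contains all the probability needed for Theorem~\ref{main}.
We control a whole decreasing rearrangement by one union bound, with a threshold that
depends on the rank. This device is used in \cite[Section~3]{GLMP} for the lengths of
projected Gaussian vectors.

\begin{lemma}\label{hits}
Let $8\leq k\leq m/2$, $q\geq2$ and $0<\gamma\leq1/2$. For every non-empty
$J\subset[m]$ let $\Psi_J\subset B_2^m$ be a set with $|\Psi_J|\leq q^{|J|}$.
Then there is $I\subset[m]$, with $k\leq|I|\leq3k$, having the following property.
For every non-empty $J\subset I$ and every $\psi\in\Psi_J$ there is
$H\subset I\setminus J$ such that
$$
  |H|\leq(1-\gamma)|J|
  \qquad\text{and}\qquad
  \sum_{i\in I\setminus(J\cup H)}|\psi_i|
  \leq C\sqrt q\,(qk)^{\gamma}\,\frac{k}{\sqrt m}.
$$
\end{lemma}

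\begin{proof}
Put $\mu=2k$ and $p=\mu/m$, so that $\sqrt{p\mu}=2k/\sqrt m$. Let $I$ contain each
element of $[m]$ independently with probability $p$. By Chebyshev's inequality,
$k\leq|I|\leq3k$ with probability at least $1-2/k\geq3/4$.

For integers $1\leq s\leq2j$ define $\tau(s,j)>0$ by
$$
  \tau(s,j)^2=\frac{16ep}{j}\Big(\frac{eq\mu}{s}\Big)^{s/j}.
$$
Consider the triples $(J,\psi,G)$ such that $J$ and $G$ are disjoint subsets of $I$,
$|J|=s$, $|G|=j$, $\psi\in\Psi_J$, and $|\psi_i|\geq\tau(s,j)$ for all $i\in G$.
A vector in $B_2^m$ has at most $\tau^{-2}$ coordinates of modulus at least $\tau$.
Hence the expected number of such triples is at most
$$
  \binom ms q^s\,\frac{\tau(s,j)^{-2j}}{j!}\,p^{s+j}
  \leq\Big(\frac{eq\mu}{s}\Big)^s\Big(\frac{ep}{j\,\tau(s,j)^2}\Big)^j=16^{-j}.
$$
Since $\sum_{j\geq1}2j\,16^{-j}<1/2$, we can fix a set $I$ with $k\leq|I|\leq3k$ for
which there is no such triple, for any $1\leq s\leq2j$.

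Let $J\subset I$, $|J|=s\geq1$, and $\psi\in\Psi_J$. Denote by
$\psi_1^*\geq\psi_2^*\geq\dots$ the decreasing rearrangement of
$(|\psi_i|)_{i\in I\setminus J}$. By the choice of $I$,
$$
  \psi_j^*<\tau(s,j)\qquad\text{whenever } s/2\leq j\leq|I\setminus J|.
$$
Let $H$ consist of the positions of the $\lfloor(1-\gamma)s\rfloor$ largest of these
numbers, or let $H=I\setminus J$ if there are fewer. As $\gamma\leq1/2$, it suffices
to estimate the sum of $\tau(s,j)$ over $(1-\gamma)s<j\leq3k$.

First let $(1-\gamma)s<j\leq2s$. Then $1/j\leq2/s$ and $s/j\leq1+2\gamma$. Since
$1\leq eq\mu/s\leq eq\mu$,
$$
  \tau(s,j)^2\leq\frac{32ep}{s}\cdot\frac{eq\mu}{s}\,(eq\mu)^{2\gamma}.
$$
There are at most $2s$ such indices $j$, so they contribute at most
$C\sqrt q\,(q\mu)^\gamma\sqrt{p\mu}$.

Now let $2s<j\leq3k$. The function $t\mapsto(eq\mu/t)^t$ increases on $(0,q\mu]$, and
$s<j/2\leq q\mu$. Therefore $(eq\mu/s)^{s/j}\leq(2eq\mu/j)^{1/2}$, and these indices
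contribute at most
$$
  C\sqrt p\,(q\mu)^{1/4}\sum_{j\leq3k}j^{-3/4}\leq Cq^{1/4}\sqrt{p\mu}.
$$
Adding the two contributions proves the lemma.
\end{proof}

We apply the lemma to finite norming sets of functionals, as in Mazur's construction
of basic sequences. Random subsets are used in \cite{Ta} to extract copies of
$\ell_\infty^k$, with a distortion depending on a Rademacher average. No such average
enters the next statement.

\begin{theorem}\label{selection}
Let $\alpha>0$, and let $x_1,\dots,x_m$ be vectors in a normed space such that
$$
  \alpha\|a\|_\infty\leq\Big\|\sum_{i=1}^m a_ix_i\Big\|\leq\|a\|_2
  \qquad\text{for all } a\in\R^m .
$$
Let $8\leq k\leq m/2$, $0<\gamma\leq1/2$ and $R=\lceil\gamma^{-1}\log(4k)\rceil$.
Then some $k$ of these vectors have unconditional constant at most
$$
  CR\Big(1+\frac{\sqrt R\,(Rk)^\gamma}{\alpha}\cdot\frac{k}{\sqrt m}\Big).
$$
\end{theorem}

\begin{proof}
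Write $\|a\|=\|\sum_i a_ix_i\|$ for $a\in\R^m$, and put $\theta=1/(2R)$.
For every non-empty $J\subset[m]$ take a $\theta$-net of the unit sphere of
$(\R^J,\|\cdot\|)$ with at most $(1+2/\theta)^{|J|}\leq(5R)^{|J|}$ points. For each
point of the net choose a norming functional of norm one on $(\R^m,\|\cdot\|)$, and
let $\Psi_J$ be the set of these functionals. Then
\begin{equation}\label{norming}
  \max_{\psi\in\Psi_J}\langle\psi,y\rangle\geq(1-\theta)\|y\|
  \qquad\text{for all } y\in\R^J .
\end{equation}
Since $\|\cdot\|\leq\|\cdot\|_2$, we have $\Psi_J\subset B_2^m$. Let $I$ be given by
Lemma~\ref{hits} with $q=5R$. The sums in that lemma are then bounded by
$$
  V:=C\sqrt R\,(Rk)^\gamma\,\frac{k}{\sqrt m}.
$$

Fix $a\in\R^m$ supported on $I$, and for $t\geq0$ set
$$
  \Phi(t)=\max\big\{\|a\one_J\| \,:\, J\subset I,\ |J|\leq t\big\}.
$$
Thus $\Phi(t)=0$ for $t<1$. Let $J\subset I$ with $1\leq|J|\leq t$. Choose
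$\psi\in\Psi_J$ for $y=a\one_J$ according to \eqref{norming}, and let $H$ be the
corresponding set from Lemma~\ref{hits}. Then
\begin{align*}
  (1-\theta)\|a\one_J\|\leq\langle\psi,a\one_J\rangle
  &=\langle\psi,a\rangle-\langle\psi,a\one_H\rangle
     -\langle\psi,a\one_{I\setminus(J\cup H)}\rangle\\
  &\leq\|a\|+\Phi\big((1-\gamma)t\big)+V\|a\|_\infty .
\end{align*}
Consequently, for all $t\geq0$,
$$
  (1-\theta)\,\Phi(t)\leq\Phi\big((1-\gamma)t\big)+(1+V/\alpha)\|a\| .
$$
We iterate this $R$ times, starting from $t=3k$. Since $3k(1-\gamma)^R<1$ and
$(1-\theta)^R\geq1/2$, we obtain
$$
  \|a\one_J\|\leq\Phi(3k)\leq2R\,(1+V/\alpha)\|a\|
  \qquad\text{for every } J\subset I .
$$
Every change of signs of $a$ has the form $a-2a\one_J$. Hence $(x_i)_{i\in I}$ has
unconditional constant at most $1+4R(1+V/\alpha)$, and the same is true of any $k$ of
these vectors.
\end{proof}

\section{Proof of the main theorem.}

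\begin{proof}[Proof of Theorem~\ref{main}]
By John's theorem, $\ubc(E)\leq\sqrt k$ for every $k$-dimensional space $E$. This
settles the case $k<8$. It also settles the case $k>n/4$, since then
$\sqrt k\leq2k/\sqrt n$, while the hypothesis of the second assertion forces $n<16$.
So assume $8\leq k\leq n/4$. We apply Theorem~\ref{selection} to the vectors given by
Fact~\ref{DR}, for which $m\geq n/2$ and $\alpha=\alpha_0$.

For the first assertion take $\gamma=1/\log(4k)$. Then $R\leq C\log^2k$ and
$(Rk)^\gamma\leq C$. The span $E$ of the selected vectors satisfies
$$
  \ubc(E)\leq C\log^2k\,\Big(1+\frac{k}{\sqrt n}\,\log k\Big).
$$

For the second assertion take $\gamma=\delta$, so that $R\leq C\delta^{-1}\log k$.
Since $k/\sqrt n\leq n^{-\delta}\leq k^{-2\delta}$,
$$
  \sqrt R\,(Rk)^\delta\,\frac{k}{\sqrt n}\leq R\,k^{-\delta}\leq C(\delta).
$$
Therefore $\ubc(E)\leq C(\delta)\log k$.
\end{proof}

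\begin{proof}[Proof of Corollary~\ref{dual}]
The statement on sections is Theorem~\ref{main} for the space with unit ball $K$.
For projections, apply it to the polar body $K^\circ$ and obtain a subspace $E$.
The polar of $K^\circ\cap E$ inside $E$ is the orthogonal projection of $K$ onto $E$.
Polarity preserves Banach--Mazur distances between centrally symmetric bodies and maps
unconditional bodies to unconditional bodies, so the result follows.
\end{proof}

\section{Sharpness.}

Throughout this section $N=2n$, and $X_n\subset\R^N$ is the subspace from
Fact~\ref{Kashin}. For the reader's convenience we begin with a short proof of the
Figiel--Johnson bound.

\begin{proof}[Proof of \eqref{FJbound}]
Equip $X_n$ with $\|\cdot\|_\infty$. Let $v_1,\dots,v_k\in X_n$ have unconditional
constant $u$ and span $E$, and normalize them by $\|v_j\|_2=1$. If
$\|\sum_j a_jv_j\|_\infty\leq1$, then $\sum_j|a_j||v_j(i)|\leq u$ for every $i\leq N$.
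Summing over $i$ gives $\kappa\sqrt n\,\|a\|_1\leq2nu$. The convex hull of the vectors
$\pm v_j$ has volume at most $2^k/k!$, so Fact~\ref{Vaaler} yields
$$
  2^k\leq\operatorname{vol}_k(E\cap B_\infty^N)
  \leq\Big(\frac{2u\sqrt n}{\kappa}\Big)^k\,\frac{2^k}{k!}.
$$
Thus $u\geq\kappa k/(2e\sqrt n)$.
\end{proof}

We turn to Theorem~\ref{lower}, and from now on we assume that $n$ is large enough.
Set
$$
  b=\lfloor n^{1/200}\rfloor,\qquad
  d=\Big\lfloor\frac{\log n}{700\log\log n}\Big\rfloor,\qquad
  Q=\lceil3d^2\log_2N\rceil,\qquad r=b^{51},
$$
and $s_l=b^6Q^l$ for $1\leq l\leq d$. The number $b$ exceeds every fixed power of
$\log n$. Since $Q\leq\log^3n$, we have $2Q^d\leq2n^{3/700}\leq b$. Hence
\begin{equation}\label{sizes}
  s_1+\dots+s_l\leq2s_l\leq b^7\qquad\text{for } l\leq d .
\end{equation}
By a \emph{system} we mean a sequence $(R_j,\pi_j)_{j\leq r}$, where the sets
$R_j\subset[N]$ are pairwise disjoint, $|R_j|\leq b^5$, and $\pi_j\in R_j$.

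The proof uses two lemmas. The first says that a long unconditional sequence in
$(X_n,\|\cdot\|_\infty)$ contains many vectors which essentially live on small
disjoint sets.

\begin{lemma}\label{peaks}
Let $k\geq n^{0.49}$, and let $v_1,\dots,v_k\in X_n$ have unconditional constant at
most $d^2$ with respect to $\|\cdot\|_\infty$. After reordering these vectors and
multiplying them by non-zero scalars, one can find a system such that
$v_j(\pi_j)=\|v_j\|_\infty=1$ for all $j\leq r$, and
\begin{equation}\label{tails}
  \sum_{j\in A,\ i\notin R_j}|v_j(i)|\leq\frac2d
\end{equation}
for every $i\leq N$ and every $A\subset[r]$ with $|A|\leq b^7$.
\end{lemma}

\begin{proof}
Normalize each $v_j$ so that $v_j(\pi_j)=\|v_j\|_\infty=1$ for some $\pi_j\in[N]$, and
put $W=\max_i\sum_{j\leq k}|v_j(i)|$. Then $\sum_jv_j(i)^2\leq W$ for every $i$.
By the hypothesis and the usual bound for the maximum of $N$ Rademacher sums,
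$$
  W=\max_{\eps}\Big\|\sum_j\eps_jv_j\Big\|_\infty
  \leq d^2\,\E_\eps\Big\|\sum_j\eps_jv_j\Big\|_\infty
  \leq d^2\sqrt{2W\log(2N)} .
$$
So $W\leq2d^4\log(2N)$. By Fact~\ref{Kashin},
$$
  \kappa\sqrt n\,\sum_j\|v_j\|_2\leq\sum_j\|v_j\|_1\leq2nW .
$$
Since $\sqrt n/k\leq n^{0.01}\leq4b^2$, at least $k/2$ of the vectors satisfy
$\|v_j\|_2\leq16Wb^2/\kappa$, and hence $d^2\|v_j\|_2^2\leq b^5$. We keep only these
vectors and define
$$
  R_j=\{i: |v_j(i)|>1/d\},\qquad T_j=\{i: |v_j(i)|>b^{-8}\}.
$$
Then $\pi_j\in R_j\subset T_j$, $|R_j|\leq b^5$ and $|T_j|\leq b^{21}$.

Each $i$ belongs to at most $Wb^8\leq b^9/2$ of the sets $T_j$. Thus each $T_j$ meets
at most $b^{30}/2$ of them, itself included. A greedy choice gives at least
$k/b^{30}\geq b^{68}\geq r$ pairwise disjoint sets $T_j$, and we number $r$ of them
first. Given $i$, at most one $j\leq r$ has $i\in T_j$, and this $j$ contributes at
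most $1/d$ to the sum in \eqref{tails}. The other $j\in A$ contribute at most
$|A|\,b^{-8}\leq1/d$ in total.
\end{proof}

The second lemma provides the coding. In \cite{MR} an initial segment of a sequence
of sets determines the size of the next set injectively. In dimension $N$ there are
too few sizes for this. Instead, an initial segment will determine a sparse random
set in which the next set has to lie.

A \emph{word} of length $l$, where $1\leq l\leq d-1$, is a sequence
$F=(F_1,\dots,F_l)$ of subsets of $[N]$ with $|F_i|=s_i$. Its \emph{support} is
$F_1\cup\dots\cup F_l$, and we put
$$
  h(F)=s_{l+1}/d^2 .
$$
By the choice of $Q$ we have $h(F)\geq3s_l\log_2N\geq6b^6$. By \eqref{sizes} there are
at most $N^{2s_l}$ words of length $l$. It follows that there are at most $2^{b^8/2}$
words in total, and that
\begin{equation}\label{kraft}
  \sum_F2^{-h(F)}\leq\sum_{l<d}N^{-s_l}\leq1 .
\end{equation}

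\begin{lemma}\label{coding}
One can assign a set $\Gamma(F)\subset[N]$ to every word $F$ so that the following
holds.
\begin{enumerate}
\item[(i)] If $\Omega\subset[N]$ and $|\Omega|\leq b^{20}$, then fewer than $N$ words
$G$ satisfy $|\Gamma(G)\cap\Omega|>h(G)$.
\item[(ii)] For every system there is $Z\subset[N]$, with $|Z|\leq2b^{36}$, such that
any two distinct words $F$ and $G$, neither of which is supported in $Z$, satisfy
\begin{gather}
  |\{j\leq r: \pi_j\in\Gamma(F)\}|\geq b^{37}/2, \label{many}\\
  |\{j\leq r: \pi_j\in\Gamma(F),\ R_j\cap\Gamma(G)\neq\emptyset\}|\leq2b^{28}.
  \label{few}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
Put each $i\in[N]$ into each $\Gamma(F)$ with probability $b^{-14}$, all choices being
independent. We show that (i) and (ii) hold with probability tending to one.

Fix $\Omega$ as in (i). The mean of $|\Gamma(G)\cap\Omega|$ is at most
$b^6\leq h(G)/6$, so by Fact~\ref{Chernoff} it exceeds $h(G)$ with probability at most
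$2^{-h(G)}$. These events are independent for different words. By \eqref{kraft}, the
probability that at least $N$ of them occur is at most $1/N!$. Hence (i) fails with
probability at most $2^N/N!$.

Now fix a system. Call an ordered pair $(F,G)$ of distinct words \emph{bad} if
\eqref{many} or \eqref{few} fails. Since the sets $R_j$ are disjoint, both left-hand
sides are sums of $r$ independent indicators. The first has mean $b^{-14}r=b^{37}$,
and the second has mean at most $b^{-14}\cdot b^{5-14}r=b^{28}$. So a given pair is
bad with probability at most
$$
  e^{-b^{37}/8}+e^{-b^{28}/3}\leq e^{-b^{28}/4}.
$$
Pairs with no word in common are independent. Therefore the probability that there are
$b^{29}$ bad pairs, no two of which share a word, is at most
$$
  \big(2^{b^8}e^{-b^{28}/4}\big)^{b^{29}}\leq e^{-b^{57}/5}.
$$
A pair $(R_j,\pi_j)$ is described by a list of $b^5$ elements of $[N]$ starting with
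$\pi_j$, so there are at most $N^{b^{56}}$ systems. Thus, with probability tending to
one, no system has $b^{29}$ such pairs.

On this event, given a system, take a maximal collection of bad pairs, no two of which
share a word. Let $Z$ be the union of the supports of the words involved. By
\eqref{sizes}, $|Z|\leq2b^{29}b^7=2b^{36}$. By maximality, every bad pair contains a
word supported in $Z$. This is (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Fix $\Gamma$ as in Lemma~\ref{coding}. Call a sequence $(G_1,\dots,G_d)$ of subsets of
$[N]$ \emph{special} if $|G_l|=s_l$ for all $l$, and
$G_l\subset\Gamma(G_1,\dots,G_{l-1})$ for $2\leq l\leq d$. Define a norm on $\R^N$ by
$$
  \|x\|=\max\Big\{\|x\|_\infty,\ \max_{(G_1,\dots,G_d)\ \mathrm{special}}\
  \Big|\sum_{l=1}^d\frac1{s_l}\sum_{i\in G_l}x(i)\Big|\Big\}.
$$
Then $\|x\|_\infty\leq\|x\|\leq d\|x\|_\infty$. Let $X=(X_n,\|\cdot\|)$.

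Suppose that $v_1,\dots,v_k\in X$, where $k\geq n^{0.49}$, have unconditional
constant $u$. We show that $u\geq(d-3)/5$, which proves the theorem. We may assume
that $u\leq d$. Then the unconditional constant with respect to $\|\cdot\|_\infty$ is
at most $d^2$, and Lemma~\ref{peaks} provides a normalization of the vectors and a
system $(R_j,\pi_j)_{j\leq r}$. Let $Z$ be the set given by Lemma~\ref{coding}(ii).
Call an index $j\leq r$ \emph{free} if $R_j\cap Z=\emptyset$, and call a word
\emph{free} if it is not supported in $Z$. All but at most $2b^{36}$ indices are free.

\smallskip

\emph{Step 1: choice of a special sequence.}
We construct pairwise disjoint sets $A_1,\dots,A_d$ of free indices, with
$|A_l|=s_l$, having the following properties. If
$$
  F_l=\{\pi_j: j\in A_l\},\qquad \Omega_l=\bigcup_{j\in A_l}R_j,
$$
then $(F_1,\dots,F_d)$ is special, and for $2\leq l\leq d$,
\begin{equation}\label{sparse}
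  |\Gamma(G)\cap\Omega_l|\leq h(G)
  \quad\text{for every free word } G\neq(F_1,\dots,F_{l-1}).
\end{equation}

Let $A_1$ be any set of $s_1$ free indices. Suppose that $A_1,\dots,A_{l-1}$ have been
chosen. The word $F=(F_1,\dots,F_{l-1})$ is free, and there are other free words. Let
$P$ be the set of free indices $j\notin A_1\cup\dots\cup A_{l-1}$ with
$\pi_j\in\Gamma(F)$. By \eqref{many},
$$
  |P|\geq b^{37}/2-2b^{36}-b^7\geq b^{37}/4 .
$$
For a free word $G\neq F$ put $g_G(j)=b^{-5}|R_j\cap\Gamma(G)|\in[0,1]$. By
\eqref{few}, the average of $g_G$ over $P$ is at most $8b^{-9}$. We obtain $A_l$ from
$P$ by sampling twice.

First let $P'$ be a uniformly random subset of $P$ of size $b^{15}$. The sum of $g_G$
over $P'$ has mean at most $8b^6$, so by Fact~\ref{Chernoff} it reaches $b^8$ with
probability at most $2^{-b^8}$. There are at most $2^{b^8/2}$ words, and so we can fix
$P'$ such that
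\begin{equation}\label{first}
  \sum_{j\in P'}g_G(j)\leq b^8\qquad\text{for every free word } G\neq F .
\end{equation}
Let $\Omega=\bigcup_{j\in P'}R_j$. Then $|\Omega|\leq b^{20}$. Let $\mathcal G$ be the
set of free words $G\neq F$ with $|\Gamma(G)\cap\Omega|>h(G)$. By
Lemma~\ref{coding}(i), $|\mathcal G|<N$.

Next let $A_l$ be a uniformly random subset of $P'$ of size $s_l\leq b^7$. For
$G\in\mathcal G$, the sum of $g_G$ over $A_l$ has mean at most $1$ by \eqref{first},
so it reaches $b$ with probability at most $2^{-b}<1/N$. Hence we can fix $A_l$ such
that
$$
  |\Gamma(G)\cap\Omega_l|=b^5\sum_{j\in A_l}g_G(j)\leq b^6\leq h(G)
  \qquad\text{for all } G\in\mathcal G .
$$
For the remaining free words $G\neq F$, inequality \eqref{sparse} follows from
$\Omega_l\subset\Omega$. Since $A_l\subset P$, we have $F_l\subset\Gamma(F)$. This
finishes the construction.

\smallskip

\emph{Step 2: two vectors which differ by signs.}
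Put
$$
  x^\pm=\sum_{l=2}^d(\pm1)^l\sum_{j\in A_l}v_j,\qquad
  y^\pm=\sum_{l=2}^d(\pm1)^l\sum_{j\in A_l}v_j\one_{R_j}.
$$
Then $\|x^+\|\leq u\|x^-\|$. By \eqref{sizes} and \eqref{tails},
$\|x^\pm-y^\pm\|\leq d\cdot(2/d)=2$. The vectors $y^\pm$ are supported on
$\Omega_2\cup\dots\cup\Omega_d$, which is disjoint from $Z$. They satisfy
$\|y^\pm\|_\infty\leq1$, vanish on $F_1$, and equal $(\pm1)^l$ on $F_l$ for $l\geq2$.
Testing $y^+$ on the special sequence $(F_1,\dots,F_d)$ gives $\|y^+\|\geq d-1$.

We claim that $\|y^-\|\leq3$. Let $(G_1,\dots,G_d)$ be special, and set
$$
  t_l=\frac1{s_l}\sum_{i\in G_l}y^-(i)\in[-1,1].
$$
Let $l_0$ be the first index with $G_{l_0}\neq F_{l_0}$, or $l_0=d+1$ if there is
none. The terms with $l<l_0$ are $0,1,-1,1,\dots$, so their sum is $0$ or $1$. If
$t_l=0$ for all $l\geq l_0$, we are done. Otherwise let $l_1\geq l_0$ be the first
index in this range with $t_{l_1}\neq0$.

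Let $l>l_1$ and $G=(G_1,\dots,G_{l-1})$. This word is free, because $G_{l_1}$ meets
the support of $y^-$. It is not an initial segment of $(F_1,\dots,F_d)$, because
$G_{l_0}\neq F_{l_0}$. So \eqref{sparse} applies to $G$ and to each of
$\Omega_2,\dots,\Omega_d$. Since $G_l\subset\Gamma(G)$ and $h(G)=s_l/d^2$,
$$
  |t_l|\leq\frac1{s_l}\sum_{\nu=2}^d|\Gamma(G)\cap\Omega_\nu|\leq\frac1d .
$$
Thus each of the three groups $l<l_0$, $l=l_1$ and $l>l_1$ contributes at most $1$ to
$|\sum_lt_l|$. This proves the claim.

We conclude that $d-3\leq\|x^+\|\leq u\|x^-\|\leq5u$, as required.
\end{proof}

\section{Concluding remarks.}

The estimate of Figiel and Johnson \cite{FJ} concerns the Gordon--Lewis constant.
That constant is at most the constant of local unconditional structure, which in turn
is at most $\ubc$. Theorem~\ref{main} therefore shows that for each of these three
parameters, the best value that can be guaranteed among $k$-dimensional subspaces is
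$\max\{1,k/\sqrt n\}$, up to a factor $C\log^3k$.

We do not know the exact logarithmic factors. At the transition point our results read
$$
  c\,\frac{\log n}{\log\log n}\leq u\big(n,\lceil\sqrt n\,\rceil\big)\leq C\log^3n .
$$
Nor have we found the largest $k$ for which $u(n,k)$ stays bounded.
Theorem~\ref{lower} shows that it is smaller than $n^{0.49}$, and this exponent was
not optimized.

Finally, there is a related question without central symmetry. Gluskin, Litvak and
Tomczak-Jaegermann \cite{GLT} constructed a convex body in $\R^n$ all of whose
projections of rank $k$ are at distance at least $ck/\sqrt{n\log n}$ from every
centrally symmetric body. Our argument does not decide whether this is sharp, because
the induction in Theorem~\ref{selection} uses both $\psi$ and $-\psi$ as functionals of
norm one.

\end{document}
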